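# Global existence of large solutions to the compressible Euler equations with physical vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find all smooth initial data for which a finite mass of isentropic gas with a physical vacuum boundary expands in one space dimension without ever forming a singularity. For every $\gamma>1$ and data of any size, this happens if and only if each Riemann invariant decreases on a single interval and two explicit functions of one variable are positive. These functions are derivatives of order $\frac{\gamma+1}{\gamma-1}$ of integrals of the data, and they determine the motion of the vacuum boundary. We then use the criterion to construct open sets of global solutions in two and three dimensions, without symmetry. The gas initially forms a shell around a large convex surface, and its profile across the shell may be any outgoing, nondegenerate profile satisfying the criterion. Earlier global existence theorems required data that are nearly affine or of small density.

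## 1. Introduction

This paper concerns the global existence of smooth solutions to the isentropic Euler equations
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\rho^\gamma=0,\qquad\gamma>1,$$
when the gas fills a bounded region $\Omega(t)\subset\mathbb R^d$ surrounded by vacuum.

Away from vacuum, the one-dimensional question has a complete answer. By the work of Lax [15] and of Chen, Pan & Zhu [4], a smooth solution is global exactly when both Riemann invariants are initially nondecreasing. See [3] for data with vacuum at infinity. In several dimensions, Serre [18] and Grassin [10] constructed global expanding flows whose sound speed is small and smooth across the edge of the gas.

For a *physical vacuum* boundary, which is accelerated by the pressure, local well-posedness is due to Coutand & Shkoller [6, 7], Jang & Masmoudi [13, 14], and Ifrim & Tataru [12]. Sideris [21] found global affine solutions. Their stability was proved by Hadžić & Jang [11] for $\gamma\le\frac53$ and by Shkoller & Sideris [20] for all $\gamma$. Parmeshwar, Hadžić & Jang [17] treated general density profiles of small amplitude with nearly linear outgoing velocity, and Disconzi, Hu & Luo [9] obtained spherically symmetric relativistic solutions of small density.

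Each of these global theorems perturbs either an affine motion or the free flight of particles. For other data, to our knowledge, no criterion for global existence was available even in one dimension. Serre [19, §3] studied shock-free one-dimensional flows with accelerated boundaries, assuming that they exist, and related their behavior as $t\to\pm\infty$. His argument contains a weaker form of the necessity of condition (A) below.

We solve the one-dimensional problem completely, and we use the solution to obtain large global solutions in every dimension.

### 1.1. The free-boundary problem

Let $h=\frac{\gamma}{\gamma-1}\rho^{\gamma-1}$ be the enthalpy, and let $\Gamma(t)=\partial\Omega(t)$ have outer normal $\nu$ and normal speed $\mathcal V$. The problem is
$$
\begin{aligned}
&u_t+u\cdot\nabla u+\nabla h=0,\qquad h_t+u\cdot\nabla h+(\gamma-1)h\operatorname{div}u=0&&\text{in }\Omega(t),\\
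&h=0,\qquad\mathcal V=u\cdot\nu&&\text{on }\Gamma(t),
\end{aligned}\tag{1.1}
$$
with $h>0$ in $\Omega(t)$. A solution is *classical* if $\Gamma$ is $C^1$ and $(u,h)$ is $C^1$ up to $\Gamma$. It is *smooth* if the same holds with $C^\infty$ in place of $C^1$.

### 1.2. Physical vacuum and compression

Initial data $(u_0,h_0)$ are *admissible* if they are smooth on $\overline{\Omega_0}$ and satisfy the physical vacuum condition $\partial_\nu h_0<0$ on $\Gamma(0)$. Throughout,
$$n=\frac2{\gamma-1},\qquad\theta=\frac1n,\qquad\lambda=\frac{n-1}2,\qquad k=\frac{n+1}2,\qquad r=\sqrt{2nh}.$$

When $d=1$ we normalize $\Omega_0=(-1,1)$ and write $\Omega(t)=(x_-(t),x_+(t))$. The Riemann invariants $w=u+r$ and $z=u-r$ satisfy
$$w_t+c_+w_x=0,\qquad z_t+c_-z_x=0,\qquad c_\pm=u\pm\theta r .$$
For admissible data, $w_0'\to-\infty$ at $x=1$ and $z_0'\to-\infty$ at $x=-1$. Thus Lax's condition always fails. The question is whether every compression wave reaches the vacuum before it breaks.

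### 1.3. The criterion

Our first condition is

**(A)** *The sets $\{w_0'<0\}$ and $\{z_0'<0\}$ are intervals.*

Under (A), $\{w_0'<0\}=(x^*,1)$ for some $x^*\in(-1,1)$. Put $v_1=u_0(1)$ and $v_*=\max w_0$. For $v\in[v_1,v_*)$, let $x(v)\in(x^*,1]$ solve $w_0(x(v))=v$, and define
$$\Phi_+(v)=\int_{x(v)}^1\big[(v-u_0(x))^2-2nh_0(x)\big]^{\lambda}dx,\qquad F_+=\frac1{\Gamma(n)}D^{n+1}\Phi_+ .$$
Here $D^{n+1}$ is the Riemann–Liouville derivative based at $v_1$, which is an ordinary derivative when $n$ is an integer. Equivalently, $F_+$ is the unique solution of Abel's equation
$$\Phi_+(v)=\frac1n\int_{v_1}^v(v-v')^nF_+(v')\,dv'.\tag{1.2}$$
We shall see that $F_+$ is smooth on $[v_1,v_*)$. Let $F_-$ be the same function formed from the reflected data $(-u_0(-x),h_0(-x))$. Our second condition is

**(B)** *The functions $F_+$ and $F_-$ are strictly positive.*

For $\gamma=3$, (B) says that $w_0''<0$ wherever $w_0'<0$, and $z_0''>0$ wherever $z_0'<0$. For the shallow water equations, $\gamma=2$, it says that $\Phi_\pm'''>0$.

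### 1.4. Main results

**Theorem 1 (Criterion in 1-d).** *Let $d=1$ and $\gamma>1$. For admissible data, the following are equivalent:*

1. *problem (1.1) has a classical solution for all $t\ge0$;*
2. *problem (1.1) has a smooth solution for all $t\geq0$, with $h_x\neq0$ on $\Gamma(t)$;*
3. *conditions (A) and (B) hold.*

*In this case the classical solution is unique, and the right boundary moves according to*
$$\int_{v_1}^{\dot x_+(t)}F_+(v)\,dv=t.\tag{1.3}$$

Applied to $(\pm u_0,h_0)$, the theorem also classifies the solutions that exist for all $t\in\mathbb R$. For example, gas released from rest with $h_0=\cos(\pi x/2)$ stays smooth forever, for every $\gamma$ (Corollary 1).

Call one-dimensional data *nondegenerate* if $w_0$ and $z_0$ each have exactly one critical point, at which the second derivative is nonzero. This implies (A). For nondegenerate data satisfying (B), Theorem 3 gives the limiting state explicitly.

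Now let $d\ge2$. Let $\Sigma\subset\mathbb R^d$ be a smooth closed hypersurface with positive principal curvatures, and let $P(\omega)$ be its point with outer normal $\omega$. On $\mathcal M=S^{d-1}\times[-1,1]$, with coordinates $(\omega,s)$, take smooth scalar functions $\bar u_0,\bar h_0$. We call $(\bar u_0,\bar h_0)(\omega,\cdot)$ a *column*. We consider the data
$$\overline{\Omega_0}=\xi_0(\mathcal M),\qquad\xi_0=LP+\eta_0,\qquad u_0\circ\xi_0=v_0,\qquad h_0\circ\xi_0=(1-s^2)g_0,$$
where $\eta_0,v_0,g_0$ are smooth and
$$\|\eta_0-s\omega\|_{C^M}+\|v_0-\bar u_0\omega\|_{C^M}+\big\|g_0-\bar h_0/(1-s^2)\big\|_{C^M}\le\epsilon.\tag{1.4}$$

**Theorem 2 (Large solutions in several dimensions).** *Let $d\ge2$ and $\gamma>1$. Suppose that each column is admissible and nondegenerate, satisfies (B), and has $\min z_0>0$. Let $\bar\zeta(t,\omega,\cdot)$ be its one-dimensional flow map.*

*There is an integer $M$ such that, for each $\vartheta>0$, the following holds if $L$ is large enough and $\epsilon$ is small enough. All data satisfying (1.4) launch a unique global smooth solution of (1.1) with physical vacuum boundary. Its flow map $\xi(t):\mathcal M\to\overline{\Omega(t)}$ satisfies*
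$$\|\xi_t-\bar\zeta_t\,\omega\|_{C^2(\mathcal M)}\le\vartheta,\qquad\|\xi_t-v_\infty\|_{C^2(\mathcal M)}\le C(1+t)^{1-\gamma}\qquad(t\ge0)$$
*for some embedding $v_\infty:\mathcal M\to\mathbb R^d$.*

The condition $\min z_0>0$ says that all of the gas moves outward for all time. One example is $\bar h_0=g(\omega)\cos(\pi s/2)$ and $\bar u_0=u_*(\omega)$, for any smooth $g>0$ and $u_*>\sqrt{2ng}$. Vorticity is allowed.

If lengths are divided by $L$, these data have size one and gradients of size $L$, as in Christodoulou's short pulse method [5]. The density and the velocity change by amounts of order one before the spreading of the surface has any effect.

Conditions (A) and (B) are also necessary for bounds that are uniform in $L$ (Remark 1). We do not prove breakdown at fixed $L$ when they fail, and we do not classify general data for $d\ge2$.

### 1.5. Outline

Section 2 collects weighted inequalities and solves a degenerate linear wave equation.

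Section 3 proves Theorem 1. The linearization by the hodograph method is classical [8], and Carrier & Greenspan [1] used it at a moving shoreline. We use it in global characteristic coordinates. The main point is a positivity principle: under (A), the whole solution is regular as soon as the two boundary curves are. We compute those curves with a continuation of the entropy kernel of Lions, Perthame & Tadmor [16].

Section 4 proves Theorem 2. We use the weighted norms of [14], and we let the highest norm grow in time, as in [20]. The estimates must be uniform in the aspect ratio of the shell. We accept a polynomial loss at the top order and remove it at lower orders.

## 2. Notation, Hardy inequalities, and a degenerate wave equation

### 2.1. Weighted norms

On $\mathcal M$ put $\mathbf d=1-s^2$. Let $Z^I$ denote $\partial_s^j$ composed with $|I|-j$ of the rotation fields $\omega_i\partial_l-\omega_l\partial_i$, and put $q_I=\frac n2+j$. Define
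$$\|f\|_{[q]}^2=\int_{\mathcal M}\mathbf d^{\,q}|f|^2\,d\omega\,ds,\qquad\|f\|_N^2=\sum_{|I|\le N}\|Z^If\|_{[q_I]}^2 .$$
The same notation is used for functions on $[-1,1]$. Hardy's inequality reads
$$\|f\|_{[q]}\lesssim\|f\|_{[q+2]}+\|\partial_sf\|_{[q+2]},\qquad q>-1.\tag{2.1}$$

**Lemma 1.** *There is $N_0=N_0(n,d)$ such that*
$$\|\partial_sf\|_N\lesssim\|f\|_{N+2},\qquad\sup\mathbf d^{\,j/2}|Z^If|\lesssim\|f\|_{|I|+N_0}.$$
*Sets bounded in $\|\cdot\|_{N+1}$ are precompact in $\|\cdot\|_N$.*

*Proof.* The first bound follows from (2.1). Let $g=Z^If$. Applying (2.1) $\lceil n/2\rceil+1$ times bounds $\|g\|_{[\max(j-1,0)]}$ and $\|\partial_sg\|_{[j]}$, and likewise their rotational derivatives. Integrating $\partial_s(\mathbf d^jg^2)$ and using Sobolev's inequality on the sphere gives the second bound.

Finally, (2.1) gives $\|Z^If\|_{[q_I-1]}\lesssim\|f\|_{N+1}$ for $|I|\le N$. A neighborhood of the boundary therefore contributes uniformly little, and Rellich's theorem applies in the interior. ∎

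### 2.2. The Gegenbauer wave equation

Let $\mathcal L=-(1-y^2)\partial_y^2+(n+2)y\,\partial_y$ on $[-1,1]$.

**Lemma 2.** *If $B_1,B_2\in C^\infty(\mathbb R\times[-1,1])$, the equation*
$$\phi_{\tau\tau}+\mathcal L\phi=B_1\phi_\tau+B_2(1-y^2)\phi_y$$
*has a unique smooth solution for any smooth Cauchy data. It depends smoothly on parameters. In the variable $\sigma=\arccos y$, the speed of propagation is at most one.*

*Proof.* The eigenfunctions of $\mathcal L$ are the Gegenbauer polynomials $C_i$, with eigenvalues $i(i+n+1)$. Their $j$th derivatives are orthogonal for the weight $(1-y^2)^{n/2+j}$, and
$$\|C_i^{(j)}\|_{[n/2+j]}^2=\|C_i\|_0^2\prod_{l<j}(i-l)(i+l+n+1).$$
Hence $\|\phi\|_N$ is equivalent to $\|(1+\mathcal L)^{N/2}\phi\|_0$.

By the product rule, the $N$-norm of the right side of the equation is bounded by $C(\|\phi_\tau\|_N+\|\phi\|_{N+1})$. Duhamel's formula and Picard iteration give a solution for every $N$, which is smooth by Lemma 1. The last assertion follows from the usual local estimate for $\int(\phi_\tau^2+\phi_\sigma^2)\sin^{n+1}\sigma\,d\sigma$. ∎

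## 3. Global existence in one space dimension

### 3.1. Characteristic coordinates

Assume (A). The function $\kappa=r_0/\sqrt{1-x^2}$ is smooth and positive on $[-1,1]$. Therefore
$$V(a)=u_0(\cos a)+\kappa(\cos a)\sin a$$
is smooth and $2\pi$-periodic. For $a\in[0,\pi]$ we have $V(a)=w_0(\cos a)$ and $V(-a)=z_0(\cos a)$. Condition (A) provides $\alpha\in(0,\pi)$ and $\beta\in(-\pi,0)$ such that
$$V'\ge0\text{ on }[\beta,\alpha],\qquad V'\le0\text{ on }[\alpha,\beta+2\pi],\qquad V'\ne0\text{ on }[0,\alpha)\cup[\pi,\beta+2\pi).\tag{3.1}$$

We label the two families of characteristics by $a=\tau+\sigma$ and $b=\tau-\sigma$, in the strip $S=\{\tau\ge0,\ 0\le\sigma\le\pi\}$. Set
$$y=\cos\sigma,\qquad w=V(a),\qquad z=V(b),\qquad\Delta=w-z=2r,\qquad K=\Delta/\sin\sigma .$$
The segment $\tau=0$ will be the initial interval. The lines $\sigma=0$ and $\sigma=\pi$ will be the right and left vacuum boundaries.

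Smooth functions that are even and $2\pi$-periodic in $\sigma$ are smooth in $(\tau,y)$. This applies to $u=\frac12(w+z)$, to $K$, and to $h=(1-y^2)K^2/8n$. Reflection of the data corresponds to replacing $(a,b)$ by $(b+\pi,a-\pi)$ and $V$ by $-V(\cdot+\pi)$.

The *past* of $(a,b)$ is the compact set $\{(a',b')\in S:a'\le a,\ b'\le b\}$. Define
$$\mathcal R=\{(a,b)\in S:\ b<\alpha,\ a<\beta+2\pi,\ K>0\}.$$
If $a\le\alpha$ and $b<\alpha$, then $K>0$ automatically. Indeed, $V(b)\le V(|b|)\le V(a)$, with one inequality strict when $b<a$, and $K=2V'(a)$ when $b=a$. By reflection, the same is true if $b\le\beta$ and $a<\beta+2\pi$. In the remaining part, where $a>\alpha$ and $b>\beta$, the function $\Delta$ is nonincreasing in both variables. Hence $\mathcal R$ is open in $S$ and contains the past of each of its points.

We seek functions $t,x$ on $\mathcal R$ with
$$x_b=c_+t_b,\qquad x_a=c_-t_a.\tag{3.2}$$
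The compatibility condition is $\Delta t_{ab}=k\big(V'(b)t_a-V'(a)t_b\big)$. It can be written in either of the forms
$$(\Delta^kt_a)_b=-k\Delta^{k-1}V'(a)\,t_b,\qquad(\Delta^kt_b)_a=k\Delta^{k-1}V'(b)\,t_a,\tag{3.3}$$
or as $(\Delta^{n+1}t_\tau)_\tau=(\Delta^{n+1}t_\sigma)_\sigma$. In the variables $(\tau,y)$ it becomes
$$t_{\tau\tau}+\mathcal Lt=(n+1)\big[(1-y^2)(\log K)_y\,t_y-(\log K)_\tau\,t_\tau\big],\tag{3.4}$$
and (3.2) becomes
$$x_\tau=ut_\tau+\tfrac\theta2K(1-y^2)t_y,\qquad x_y=ut_y+\tfrac\theta2Kt_\tau.\tag{3.5}$$

At $\tau=0$ we prescribe $t=0$, $x=y$ and, as (3.5) requires, $t_\tau=n/\kappa(y)$. Extend $\log K$ smoothly from the past of any point of $\mathcal R$ and apply Lemma 2. By finite speed of propagation, the resulting solutions patch together. We obtain functions $t,x$ on all of $\mathcal R$, smooth in $(\tau,y)$.

On the right boundary write $t(a,a)=f(V(a))$ for $0\le a<\alpha$. Then $f$ is smooth on $[v_1,v_*)$ and $f(v_1)=0$. Since $t_\sigma=0$ there,
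$$t_a=t_b=\tfrac12V'(a)f'(V(a))\qquad\text{when }a=b.\tag{3.6}$$

### 3.2. The motion of the boundary

**Lemma 3.** *Under (A), $f'=F_+$.*

*Proof.* Fix $v_1<v'<v<v_*$. Where $w<v$, put
$$E=[(v-w)(v-z)]^\lambda=[(v-u)^2-2nh]^\lambda,\qquad\Theta=E\,\big(dx-[u+\theta(v-u)]\,dt\big).$$
Since $2\lambda\theta=1-\theta$, differentiation gives
$$d\Theta=E_w\,dw\wedge(dx-c_+dt)+E_z\,dz\wedge(dx-c_-dt).$$
This vanishes by (3.2).

Apply Stokes' theorem on the triangle bounded by the initial segment, the right boundary, and the characteristic $\mathcal C$ on which $w=v'$. In this triangle $z\le w\le v'$. On its three sides, $\Theta$ equals $E\,dx$, $-\theta(v-u)^ndt$ and $-\theta(v-w)E\,dt$, respectively. Thus
$$\int_{x(v')}^1E\big|_{t=0}\,dx=\theta\int_{v_1}^{v'}(v-u)^nf'(u)\,du-\theta\int_{\mathcal C}(v-w)E\,dt .$$
On $\mathcal C$ we have $(v-w)E\lesssim(v-v')^{\min(k,n)}$, and the total variation of $t$ stays bounded as $v'\to v$. In the limit we obtain (1.2) with $f'$ in place of $F_+$. ∎

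### 3.3. Necessity

Since (2) implies (1) trivially, we begin by showing that (1) implies (3). Let $(u,h)$ be a global classical solution, and let $\zeta(t,s)$ be the position of the particle that starts at $s$. Then $h\circ\zeta=h_0\zeta_s^{1-\gamma}$. At the right boundary this gives
$$\ddot x_+=-h_x=-h_0'(1)\,\zeta_s^{-\gamma}>0.\tag{3.7}$$

A $c_-$-characteristic, followed backward in time, ends on the initial interval or on the right boundary. By (3.7), $z\ge\min z_0$ everywhere.

Let $X(t,x_0)$ be the $c_+$-characteristic starting at $x_0\in(-1,1)$. It moves to the right relative to the particles, so it either stays in the gas forever or reaches the right boundary. Along it, $w=w_0(x_0)$, $r$ is bounded, and $\frac d{dt}r=-\theta rz_x$. The derivative $X'=\partial X/\partial x_0$ is positive, and it satisfies $w_xX'=w_0'(x_0)$ and $\frac d{dt}X'=(c_+)_xX'$. Combining these gives Lax's identity
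$$\frac d{dt}\big(r^\lambda X'\big)=\frac{1+\theta}2\,w_0'(x_0)\,r^\lambda .$$

Suppose that $w_0'(x_0)<0$ and that the characteristic stays in the gas forever. Then $\int_0^\infty r^\lambda dt<\infty$. This is impossible if $\lambda\le0$. If $\lambda>0$, it implies that the time average of $r$ tends to zero. Since $c_+=w-(1-\theta)r$, we get $X(t,x_0)/t\to w_0(x_0)$.

The same conclusion holds for $x_1<x_0$ close to $x_0$, because characteristics to the left also stay in the gas. But $w_0(x_1)>w_0(x_0)$, so the two curves cross. This is a contradiction.

Hence, if $w_0'(x_0)<0$, the characteristic from $x_0$ reaches the right boundary, and so does the one from every $x_1>x_0$. At the boundary, $w_x=u_x+nh_x/r\to-\infty$ by (3.7). Since $w_x$ keeps the sign of $w_0'(x_1)$, we have $w_0'(x_1)<0$. This and the reflected argument prove (A).

On arrival at the boundary, $w=\dot x_+$. Thus $\dot x_+$ takes every value in $[v_1,v_*)$. By (3.7), its inverse $\tilde f$ is $C^1$ with $\tilde f'>0$. The form $\Theta$ of Lemma 3 is closed in the $(t,x)$-plane as well, and the same proof shows that $\tilde f'$ solves (1.2). Hence $F_+=\tilde f'>0$. This proves (B) and (1.3).

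### 3.4. Sufficiency

Assume (A) and (B). We show that the functions of §3.1 define a global smooth solution.

*Step 1. The derivatives $t_a$ and $t_b$ are positive on $\mathcal R$.* They are positive on the initial segment. By (3.6), Lemma 3 and (B), they are positive on both vacuum boundaries. The lines $a=\alpha$ and $b=\beta$ cut $\mathcal R$ into at most four regions.

(i) *The region $a\le\alpha$, $b\ge\beta$.* Suppose that both derivatives are positive for $a<a_1$, where $0<a_1\le\alpha$. Fix $b<a_1$, and integrate the second equation of (3.3) from $a=|b|$ to $a=a_1$. If $b<0$, then $\Delta^kt_b$ starts positive and does not decrease. If $b\ge0$, it starts at zero and strictly increases. In both cases $t_b(a_1,b)>0$.

If $a_1<\alpha$, integrate the first equation of (3.3) up to the vacuum boundary, where $\Delta=0$:
$$\Delta^kt_a(a_1,b)=kV'(a_1)\int_b^{a_1}\Delta^{k-1}t_b\,db'>0 .$$
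If $a_1=\alpha$, the same equation shows that $\Delta^kt_a$ is constant along $a=\alpha$, and so equals its positive initial value. By continuity, positivity holds in the whole region.

(ii) *The region $a\ge\alpha$, $b\le\beta$.* This follows by reflection.

(iii) *The region $a\le\alpha$, $b\le\beta$.* This is a compact triangle, possibly empty. Positivity holds on its sides $a=\alpha$ and $b=\beta$ by (i) and (ii). While $t_a,t_b\ge0$, equations (3.1) and (3.3) show that $\Delta^kt_a$ is nonincreasing in $b$ and $\Delta^kt_b$ is nonincreasing in $a$. A point of failure with the largest value of $a+b$ therefore cannot exist.

(iv) *The region $a\ge\alpha$, $b\ge\beta$.* Here both monotonicities are reversed, and positivity holds where the characteristics enter. So no past contains a point of failure with the smallest value of $a+b$.

*Step 2. $f(v)\to\infty$ as $v\to v_*$.* In the triangle $0\le b\le a<\alpha$, the pair $(u,r)$ is a system of coordinates. There $t_{uu}=t_{rr}+2k\,t_r/r$, with $t=f(u)$ and $t_r=0$ on $r=0$. Poisson's formula gives
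$$t=\frac{(w-z)^{1-2k}}{B(k,k)}\int_z^wf(v)\,[(w-v)(v-z)]^{k-1}dv,\tag{3.8}$$
where $B$ is the Beta function. To justify it, note that the difference $\phi$ of the two sides solves the same equation with zero data on $r=0$. The integral of $\phi_u^2+\phi_r^2$ over $v_1+r\le u\le v-r$ is nonincreasing in $r$ for each $v<v_*$, so it vanishes.

Suppose that the increasing function $f$ is bounded. By (3.8), $t(a,0)$ is then Hölder continuous with exponent $\min(k,1)$ as a function of $w=V(a)$ near $v_*$. Since $V'(\alpha)=0$,
$$t(\alpha,0)-t(a,0)\lesssim(\alpha-a)^{2\min(k,1)} .$$
As $k>\frac12$, this contradicts $t_a(\alpha,0)>0$.

*Step 3. $t\to\infty$ at the future edge of $\mathcal R$.* Follow a line $\sigma=\text{const}$ to the point $(a_0,b_0)$ where it leaves $\mathcal R$. By Step 1, it suffices to show that $t$ is unbounded on $\mathcal R\cap\{a<a_0,\ b<b_0\}$. If $b_0=\alpha$, this follows from Step 2. If $a_0=\beta+2\pi$, it follows by reflection.

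Otherwise $a_0>\alpha$, $b_0>\beta$, and $V(a_0)=V(b_0)=v$. By (3.1), $V(\beta)<v<V(\alpha)$. Let $a_1\in(\alpha,a_0]$ and $b_1\in(\beta,b_0]$ be the smallest points of these intervals at which $V=v$. Then $a_1+b_1>0$, since otherwise $V(a_1)\ge V(-b_1)>V(b_1)$. A small closed rectangle with upper right vertex $(a_1,b_1)$ therefore lies in region (iv), except for that vertex.

The function $\Delta^{-n}$ solves (3.3), because $\Delta_{\tau\tau}=\Delta_{\sigma\sigma}$. For small $\varepsilon>0$, both derivatives of $t-\varepsilon\Delta^{-n}$ are positive on the left and lower sides of the rectangle. By the argument in (iv), they are positive throughout. Hence
$$t\ge\varepsilon\Delta^{-n}-C\tag{3.9}$$
in the rectangle, and $t$ is unbounded near its vertex. (This comparison is a local form of Chen's lower bound for the density [2].)

*Step 4. Return to physical space.* Since $t_\tau=t_a+t_b>0$, Step 3 shows that $(\tau,y)\mapsto(t,y)$ is a diffeomorphism from $\mathcal R$ onto $[0,\infty)\times[-1,1]$. By (3.5),
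$$t_\tau x_y-t_yx_\tau=2\theta K\,t_at_b>0,$$
including at $y=\pm1$. So $x$ is strictly increasing in $y$ at fixed $t$, and $(t,x)$ are smooth coordinates up to the boundary.

The functions $u$ and $h=(1-y^2)K^2/8n$ are thus smooth in $(t,x)$, and $h$ vanishes to exactly first order at the boundary. By (3.2), $w$ and $z$ are transported with speeds $c_+$ and $c_-$. By (3.5), the boundary moves with velocity $u$. This proves (2).

*Step 5. Uniqueness.* The flow map of a classical solution satisfies
$$\rho_0\zeta_{tt}+(\rho_0^\gamma\zeta_s^{-\gamma})_s=0.\tag{3.10}$$
Let $\bar\zeta$ be the smooth solution, and put $\Pi(J)=J^{1-\gamma}/(\gamma-1)$. The relative energy
$$\int\tfrac12\rho_0(\zeta_t-\bar\zeta_t)^2+\rho_0^\gamma\big[\Pi(\zeta_s)-\Pi(\bar\zeta_s)-\Pi'(\bar\zeta_s)(\zeta_s-\bar\zeta_s)\big]\,ds$$
has time derivative $\int\rho_0^\gamma\,\bar\zeta_{ts}\,O(|\zeta_s-\bar\zeta_s|^2)\,ds$. It vanishes by Gronwall's inequality. This completes the proof of Theorem 1. ∎

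### 3.5. Gas released from rest

**Corollary 1.** *Let the data be admissible, with $u_0=0$, and let $h_0$ have exactly one critical point. On each side of that point, suppose that the distance to the endpoint equals a series $\sum_{j\ge1}a_jr_0^{2j}$ with $a_j\ge0$. Then the solution is smooth for all $t\in\mathbb R$.*

*Proof.* Condition (A) is clear, and $a_1>0$ by admissibility. Termwise integration gives $\Phi_+(v)=\sum_j jB(j,k)a_jv^{2j+n-1}$. Hence
$$F_+(v)=\sum_{j\ge1}\frac{jB(j,k)\,\Gamma(2j+n)}{\Gamma(n)\,(2j-2)!}\,a_j\,v^{2j-2}>0 .$$
The factors multiplying $a_j$ grow polynomially, so the series converges for $v<v_*$. The same applies to $F_-$, and the data are invariant under time reversal. ∎

This covers all positive multiples of $h_0=\cos(\pi x/2)$ and of $h_0=1-x^{2m}$, $m\in\mathbb N$.

### 3.6. Asymptotic behavior

Let $d\varpi$ be the probability measure on $[-1,1]$ proportional to $(1-e^2)^\lambda de$.

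**Theorem 3.** *Let the data be admissible and nondegenerate and satisfy (B). There is a smooth increasing diffeomorphism $U:[-1,1]\to[\min z_0,\max w_0]$ such that*
$$\|\zeta_t(t)-U\|_{C^j}\le C_j(1+t)^{1-\gamma}\qquad\text{for every }j.\tag{3.11}$$
*It is determined by the identity, valid for all smooth $g$,*
$$\int g(U)\,\rho_0\,ds=\iint g(u_0+e\,r_0)\,d\varpi(e)\,\rho_0\,ds.\tag{3.12}$$
*For a smooth family of such data indexed by $\omega\in S^{d-1}$, (3.11) holds in $C^j(\mathcal M)$.*

*Proof. Step 1. Normal form.* The function $V$ has exactly two critical points per period, and both are nondegenerate. By the Morse lemma, $V=v_c+A\sin\chi$, where $A>0$ and $\chi$ lifts a diffeomorphism of the circle, with $\chi(\alpha)=\frac\pi2$ and $\chi(\beta)=-\frac\pi2$.

Replace the labels $a,b$ by $\chi(a),\chi(b)$. This preserves (3.2) and (3.3). By parity in $\sigma$, it is a smooth change of the variables $(\tau,y)$. Now
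$$u=v_c+Ay\sin\tau,\qquad K=2A\cos\tau,$$
and $\mathcal R$ lies between the initial curve and $\tau=\frac\pi2$. Equation (3.4) becomes
$$t_{\tau\tau}-(n+1)\tan\tau\;t_\tau+\mathcal Lt=0 .$$
Fix $\tau_1\in(0,\frac\pi2)$ above the initial curve, and consider $\tau\ge\tau_1$.

*Step 2. Estimates for $t$.* The energy $\|t_\tau\|_0^2+\|\mathcal L^{1/2}t\|_0^2$ grows at most like $\cos^{-2n-2}\tau$. The same holds with $\mathcal L^jt$ in place of $t$. So
$$\varphi=t\cos^n\tau,\qquad\psi=t_\tau\cos^{n+1}\tau$$
are bounded together with all their $y$-derivatives. In the variable $\varsigma=-\log\cos\tau$, they satisfy
$$\varphi_\varsigma=\frac\psi{\sin\tau}-n\varphi,\qquad\psi_\varsigma=-\frac{e^{-2\varsigma}}{\sin\tau}\,\mathcal L\varphi .$$
Thus all their derivatives in $(\varsigma,y)$ are bounded. Moreover, $\psi\to\psi_\infty$ and $\varphi\to\psi_\infty/n$ in $C^\infty$.

By (3.9), $\psi_\infty>0$ for $|y|<1$. On the line $a=\frac\pi2$ we have $\Delta=2A\cos^2\tau$, and $\Delta^kt_a$ is a positive constant. Since $2t_a\cos^{n+1}\tau=\psi+O(\cos\tau)$, this gives $\psi_\infty(1)>0$. Likewise $\psi_\infty(-1)>0$. Hence $\varphi$ and $\psi$ are bounded below by a positive constant.

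*Step 3. Particle paths.* By (3.5), the path $y=Y(\varsigma,s)$ of the particle $s$ solves
$$Y_\varsigma=-e^{-2\varsigma}\,\frac{(1-Y^2)\,\varphi_y}{\psi\sin\tau}.$$
Therefore $Y$ converges to a smooth increasing diffeomorphism $Y_\infty$ of $[-1,1]$, and all derivatives of $Y-Y_\infty$ are $O(e^{-2\varsigma})$.

Along the path, $\log t=n\varsigma+\log\varphi(\varsigma,Y)$, and the $\varsigma$-derivative of the last term tends to zero. So $\varsigma(t,s)-\theta\log t$ is bounded for large $t$, together with all its $s$-derivatives. Since $\zeta_t=v_c+AY\sin\tau$ and $2\theta=\gamma-1$, we obtain (3.11) with $U=v_c+AY_\infty$.

For a family of data, $v_c$, $A$, $\chi$ and the Cauchy data on $\tau=\tau_1$ are smooth in $\omega$. The equation in Step 1 does not contain $\omega$, so the same bounds hold for the $\omega$-derivatives.

*Step 4. The limiting profile.* The function $\rho\int g(u+er)\,d\varpi$ is an entropy with flux $\rho\int(u+\theta er)g(u+er)\,d\varpi$; see [16]. Both vanish at the boundary, so the integral of the entropy is conserved. Since $r\to0$ uniformly as $t\to\infty$, (3.12) follows. ∎

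## 4. Global existence in several space dimensions

We use the following consequence of [12, Theorems 1, 2 and 4]. Admissible data launch a unique smooth solution for a short time. It extends past a finite time $T$ provided that, up to that time, $(u,h)$ stays bounded in $C^2(\overline{\Omega(t)})$, $|\nabla h|$ stays bounded below on $\Gamma(t)$, and $\Gamma(t)$ stays uniformly embedded.

### 4.1. Lagrangian formulation

Put
$$\ell=1+t,\qquad\Lambda=L+t,\qquad\delta=\ell/\Lambda\le1,\qquad\mathcal D=\delta\nabla_\omega+\omega\,\partial_s,$$
where $\nabla_\omega$ is the gradient on the sphere. For a vector field $X$, write $(\mathcal DX)_{il}=\mathcal D_lX_i$. The operator $\mathcal D$ commutes with $\partial_s$. Its commutator with a rotation field is a constant linear combination of its components.

Write $\xi=LP+\ell\eta$ and $v=\xi_t$, and define
$$G=\ell^{-1}\mathcal D\xi=\frac L\Lambda\nabla_\omega P+\mathcal D\eta,\qquad\nabla=G^{-T}\mathcal D .$$
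In this section $\nabla$ denotes this operator, which is $\ell$ times the Eulerian gradient, and $\operatorname{div}X=\nabla_iX_i$. The components of $\nabla$ commute with each other.

The Jacobian of $\xi$ is $\Lambda^{d-1}\ell\det G$. Conservation of mass therefore gives $h\circ\xi=\mu\,\mathbf d\,H$, where
$$\mu=\Big(\frac{L^{d-1}}{\Lambda^{d-1}\ell}\Big)^{\gamma-1}\le\ell^{-2\theta},\qquad H=g\,(\det G)^{1-\gamma},\qquad g=g_0(\det G|_{t=0})^{\gamma-1}.$$
The Euler equations become
$$v_t+\frac\mu\ell\nabla(\mathbf dH)=0,\qquad(\ell\eta)_t=v.\tag{4.1}$$

### 4.2. Some basic inequalities

Let $\bar\eta=\bar\zeta\omega/\ell$ and $\bar v=\bar\zeta_t\omega$. By Theorem 3, they are bounded in every $C^j(\mathcal M)$, uniformly in $t$, and $\bar\zeta_s\ge c\ell$. Since $\bar\zeta_t\ge\min z_0>0$, we also have $\bar\zeta\ge ct-1$. The corresponding matrix is
$$\bar G=\frac{L\nabla_\omega P+\bar\zeta(\mathrm{Id}-\omega\otimes\omega)}\Lambda+\omega\otimes\Big(\frac{\nabla_\omega\bar\zeta}\Lambda+\frac{\bar\zeta_s}\ell\,\omega\Big).$$
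It is block triangular, and $\nabla_\omega P$ is positive definite on $\omega^\perp$. So $\bar G$ and $\bar G^{-1}$ are bounded uniformly in $t$ and in large $L$.

Let $\bar\xi=LP+\bar\zeta\omega$, and let primes denote values at $(\omega',s')$. Strict convexity of $\Sigma$ gives, for large $L$,
$$(\bar\xi-\bar\xi')\cdot\omega\ge\bar\zeta-\bar\zeta'+c\Lambda|\omega-\omega'|^2 .$$
Together with the same inequality for the points exchanged, this yields
$$|\bar\xi-\bar\xi'|\gtrsim\Lambda|\omega-\omega'|+|\bar\zeta-\bar\zeta'|\gtrsim\ell\,\big(|\omega-\omega'|+|s-s'|\big).\tag{4.2}$$

Let $N$ be a large even integer, to be fixed in Step 4 below. Put $m=N/2+N_0+5$ and $M=N+3$. We assume that on $[0,T]$
$$\|v-\bar v\|_m+\|\eta-\bar\eta\|_m\le\vartheta_0.\tag{4.3}$$
If $\vartheta_0$ is small, Lemma 1 shows that the outer inequality in (4.2) holds for $\xi$, and that
$$|G|+|G^{-1}|+|\mathcal Dv|\le C_0,\tag{4.4}$$
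with $C_0$ independent of $N$. It also gives
$$|Z^IG|+|Z^I\mathcal DG|+|Z^I\mathcal Dv|\lesssim\mathbf d^{-j/2}\qquad\text{for }|I|\le N/2+1.\tag{4.5}$$
Here and below, implicit constants may depend on $N$, but not on $L$, $T$ or small $\epsilon$. The continuation conditions hold as long as (4.3) does.

Define
$$\mathcal Q=1+\|\eta\|_N+\sum_{|I|\le N}\|\mathcal DZ^I\eta\|_{[q_I+1]} .$$
Commuting $Z^I$ with $\mathcal D$, and then using (2.1), we have
$$\|Z^IG\|_{[q_I+1]}\lesssim\mathcal Q\quad(|I|\le N),\qquad\|Z^IG\|_{[q_I]}\lesssim\mathcal Q\quad(|I|<N).\tag{4.6}$$

### 4.3. Proof of Theorem 2

*Step 1. The differentiated equation.* Fix $|I|\le N$, and put $X=Z^I\eta$, $Y=Z^Iv$ and $q=q_I$. We claim that
$$\partial_tY_i=\frac\mu\ell\Big[H\,\mathbf d^{-q}\nabla_l\big(\mathbf d^{\,q+1}T_{il}\big)+R_i\Big],\qquad\|R\|_{[q]}\lesssim\mathcal Q,\tag{4.7}$$
where
$$T_{il}=c_1\nabla_iX_l+c_2\,\delta_{il}\operatorname{div}X,\qquad c_1=\frac1{q+1},\qquad c_2=\gamma-1-c_1>0 .$$

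This is clear for $|I|=0$. Otherwise, apply $Z^I$ to
$$\nabla(\mathbf dH)=H\nabla\mathbf d+\mathbf dH\nabla\log g-(\gamma-1)\,\mathbf dH\,\nabla\log\det G .$$
The result is a sum of products of derivatives of $G$ with bounded coefficients. These products are of two types:

* Type 1 has total order at most $|I|$, with at most $j$ derivatives in $s$.
* Type 2 carries a factor $\mathbf d$ and has total order at most $|I|+1$, with at most $j+1$ derivatives in $s$.

In each product, estimate all factors but the highest by (4.5). The second bound in (4.6) then controls type 1, unless one factor has order $|I|$. The first bound in (4.6) controls type 2, unless one factor has order $|I|+1$. It also controls a type 1 factor of order $|I|$ having fewer than $j$ derivatives in $s$.

Three terms remain. Put $\mathsf B=(Z^IG)G^{-1}$, and work modulo terms already controlled.

* When all derivatives fall on $G$ in $H\nabla\mathbf d$, we get $-H[(\gamma-1)\operatorname{tr}\mathsf B+\mathsf B^T]\nabla\mathbf d$.
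* When all derivatives fall on $\mathcal DG$ in the last term, we get $-(\gamma-1)H\,\mathbf d\,\nabla\operatorname{tr}\mathsf B$.
* When one $\partial_s$ falls on $\mathbf d$ in the last term and the rest fall on $\mathcal DG$, the tangential part of $\mathcal D$ has only $j-1$ derivatives in $s$ and is controlled. The part $\omega\partial_s$ gives $-(\gamma-1)jH\operatorname{tr}\mathsf B\,\nabla\mathbf d$.

The difference $Z^IG-\mathcal DX$ is a sum of bounded smooth functions and derivatives of $G$ of lower order, with at most $j$ derivatives in $s$. So we may replace $\mathsf B_{il}$ by $\nabla_lX_i$. The $i$th component of the sum of the three terms is then
$$-H\Big\{(\gamma-1)\big[\mathbf d\,\nabla_i\operatorname{div}X+(j+1)\operatorname{div}X\,\nabla_i\mathbf d\big]+\nabla_iX_l\,\nabla_l\mathbf d\Big\}.$$
Since $c_1+c_2=\gamma-1$ and $(q+1)c_2=(\gamma-1)(j+1)$, the braces equal $\mathbf d^{-q}\nabla_l(\mathbf d^{\,q+1}T_{il})$. This proves (4.7).

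*Step 2. Curl estimates.* The two-form $dv_i\wedge d\xi_i$ on $\mathcal M$ is independent of time, and its coefficients are $O(L)$ in $C^N$. Evaluate it on pairs of components of $\mathcal D$. Each nonzero term contains a tangential vector, and hence a factor $\delta$. Dividing by $\ell$, we find that
$$(\mathcal Dv)^TG-G^T\mathcal Dv=O(L\delta/\ell)=O(1)\qquad\text{in }C^N(\mathcal M).$$

Apply $Z^I$ and use (4.4). This gives
$$|\nabla Y-(\nabla Y)^T|\le C_1|\nabla X|+R',\qquad\|R'\|_{[q+1]}\lesssim1+\|v\|_N+\|\eta\|_N.\tag{4.8}$$
Here and below, $C_1$ denotes a constant independent of $N$. Indeed, apart from bounded terms, $R'$ consists of products $Z^{I'}\mathcal Dv\,Z^{I''}G$. In these, $|I'|,|I''|<|I|$, the total order is at most $|I|$, and there are at most $j$ derivatives in $s$. The lower factor is estimated by (4.5). The higher one contains at most $N$ derivatives of $v$ or $\eta$, with at most one additional derivative in $s$.

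*Step 3. Energy estimates.* Multiply (4.7) by $\mathbf d^{\,q}Y_i$ and integrate. The operator $\nabla$ can be integrated by parts against $\det G\,d\omega\,ds$, and $\nabla(H/\det G)$ is bounded by (4.5). Hence
$$\frac12\frac d{dt}\|Y\|_{[q]}^2=-\frac\mu\ell\int H\mathbf d^{\,q+1}\big(c_1\nabla_iX_l\nabla_lY_i+c_2\operatorname{div}X\operatorname{div}Y\big)+O\Big(\frac\mu\ell\,\mathcal Q\,\|v\|_N\Big).$$

By (4.8), we may replace $\nabla_iX_l\nabla_lY_i$ by $\nabla_lX_i\nabla_lY_i$, with an error at most $|\nabla X|(C_1|\nabla X|+R')$. Next, since $Y=(\ell X)_t$ and $\nabla$ is $\ell$ times the Eulerian gradient,
$$\nabla_lY=\ell\,\partial_t\nabla_lX+\nabla_lv_i\,\nabla_iX .$$
Also, $\ell\,\partial_t\log(\mu H)=-(\gamma-1)\operatorname{div}v$. Put
$$W_I=\int\mu H\,\mathbf d^{\,q+1}\big(c_1|\nabla X|^2+c_2(\operatorname{div}X)^2\big).$$
Because $c_2/c_1\le C_1N$, these identities and (4.4) give
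$$\frac d{dt}\big(\|Y\|_{[q]}^2+W_I\big)\le\frac{C_1\sqrt N}\ell\,W_I+C\,\frac\mu\ell\,\mathcal Q\,\big(1+\|v\|_N+\|\eta\|_N\big).$$

The second equation of (4.1) gives $\frac d{dt}\|\eta\|_N^2\le\ell^{-1}\|v\|_N^2$. Let
$$\mathscr E=1+\|v\|_N^2+\|\eta\|_N^2+\sum_{|I|\le N}W_I .$$
Then $\mu\mathcal Q^2\lesssim\mathscr E$ and $\mathscr E(0)\lesssim1$. Summing over $I$, we obtain
$$\mathscr E'\le\Big(\frac{C_1\sqrt N}\ell+\frac C{\ell^{1+\theta}}\Big)\mathscr E,\qquad\text{so that}\qquad\mathscr E\lesssim\ell^{\,C_1\sqrt N}.\tag{4.9}$$

*Step 4. Removal of the growth at lower orders.* Let $p\le N-4$. By the product rule, (4.5) and Lemma 1,
$$\|\nabla(\mathbf dH)\|_p\lesssim1+\|G\|_p+\|\mathcal DG\|_p\lesssim1+\|\eta\|_{p+4}.$$
Suppose that $\|\eta\|_{p+4}\lesssim\ell^{\,e}$ for some $e\ge0$. Then (4.1) gives $\|v_t\|_p\lesssim\ell^{\,e-1-2\theta}$. Since $\eta=\ell^{-1}(\eta_0+\int_0^tv)$, it follows that
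$$\|v\|_p+\|\eta\|_p\lesssim\ell^{\,\max(e-\theta,0)} .$$

Starting from (4.9), we reach the exponent zero after at most $\lceil C_1\sqrt N/\theta\rceil$ repetitions, each of which costs four derivatives. As $C_1$ does not depend on $N$, we can fix $N$ so large that
$$N-4\lceil C_1\sqrt N/\theta\rceil\ge m+4 .$$
Then, on $[0,T]$,
$$\|v\|_{m+1}+\|\eta\|_{m+1}\lesssim1,\qquad\|v_t\|_m\lesssim\ell^{-\gamma}.\tag{4.10}$$

*Step 5. The limit $L\to\infty$ and global existence.* Fix any small $\vartheta_0$. We claim that (4.3) holds strictly for all time if $L$ is large and $\epsilon$ is small. If not, there are solutions $(\eta_i,v_i)$, with $L_i\to\infty$ and $\epsilon_i\to0$, for which equality in (4.3) first occurs at a finite time $T_i$.

By (4.10) and Lemma 1, the functions $t\mapsto v_i(\min(t,T_i))$ are equicontinuous on the compactified interval $[0,\infty]$, and they take values in a set that is compact for $\|\cdot\|_m$. Along a subsequence they converge uniformly, and $T_i\to T_\infty\in[0,\infty]$. The convergence holds in $C^2(\mathcal M)$, so the limit solves (4.1) on $[0,T_\infty)$ with
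$$\delta=0,\qquad\mu=\ell^{1-\gamma},\qquad G=\nabla_\omega P+\eta_s\otimes\omega .$$

For this matrix, $G^T\omega=(\omega\cdot\eta_s)\,\omega$, and $\det G$ is $\omega\cdot\eta_s$ times a function of $\omega$ alone. Thus the acceleration is parallel to $\omega$. Writing $\ell\eta=\zeta\omega$, we obtain
$$\zeta_{tt}+\zeta_s^{-1}\big(\bar h_0\,\zeta_s^{1-\gamma}\big)_s=0,\qquad(\zeta,\zeta_t)|_{t=0}=(s,\bar u_0).$$
This is (3.10) for each column, so $\zeta=\bar\zeta$ by uniqueness.

By Theorem 3, $\bar v$ is also continuous on $[0,\infty]$. Therefore $\sup_{[0,T_i]}\|v_i-\bar v\|_m\to0$. The same follows for $\eta_i-\bar\eta$ by averaging in time. This contradicts equality in (4.3) at $T_i$.

The solution is therefore global, and (4.3) holds for all time. Taking $\vartheta_0$ small gives the first estimate of the theorem. The second follows by integrating the bound for $v_t$ in (4.10). Finally, $\xi/\ell\to v_\infty$, so the lower bound (4.2) for $\xi$ shows that $v_\infty$ is an embedding. ∎

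**Remark 1.** Let the columns be merely admissible. Suppose that along a sequence $L\to\infty$, $\epsilon\to0$, the solutions exist on each bounded time interval, with $\xi-LP$ uniformly bounded in $C^3$ and $\det G$ uniformly bounded below there. The Arzelà–Ascoli theorem and the computation in Step 5 then give a global classical solution for each column. By Theorem 1, every column satisfies (A) and (B).
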